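# Random matrices with correlated entries at optimal resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Hermitian random matrices whose entries fall into independent classes of size at most $\alpha$, with arbitrary dependence inside each class. We prove that the matrix Dyson equation determines the resolvent and the entire spectrum down to the scale $\sqrt{\alpha/n}$, up to a factor $n^{\varepsilon}$. This scale is optimal. We assume no decay of correlations, no lower bound on variances and no regularity of the density of states. For arbitrary Gaussian matrices, we improve the error $\sqrt{v\sigma}$ in the intrinsic freeness theorems to the optimal order $v$, up to logarithms.

## 1. Introduction

Schenker and Schulz-Baldes [SS] study traces of polynomials in such matrices, and ask what holds beyond polynomials. Polynomials of fixed degree do not resolve individual eigenvalues, spectral gaps or the Green function near the real axis. These are the subject of this paper.

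For a random Hermitian $n\times n$ matrix $X$, $n\ge3$, put $A=\mathbb EX$ and
$$\mathcal S[B]=\mathbb E(X-A)B(X-A),\qquad \sigma^2=\|\mathcal S[1]\|,\qquad v^2=\sup_{\|B\|_2\le1}\mathbb E|\operatorname{Tr}B(X-A)|^2,$$
where $\|\cdot\|_2$ is the Hilbert–Schmidt norm. For $z=x+i\eta$ with $\eta>0$, let $G(z)=(X-z)^{-1}$.

We use the following standard facts [HRS, AlEK]. The Dyson equation
$$M(z)=(A-z-\mathcal S[M(z)])^{-1}\tag{1}$$
has a unique solution with $\Im M>0$. It has the form $M(z)=\int(\lambda-z)^{-1}\nu(d\lambda)$ for a positive matrix-valued measure $\nu$ of total mass $1$. The support $\Sigma$ of $\nu$ lies in $\operatorname{sp}A+[-2\sigma,2\sigma]$. In the language of [BBvH], $\Sigma=\operatorname{sp}X_{\rm free}$.

### Results

Call $X$ **$\delta$-admissible** if it is a finite sum $X=A+\sum_j\xi_j$, where the $\xi_j$ are independent, centered and Hermitian, and almost surely
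$$\|\xi_j\|_2\le\delta,\qquad \operatorname{Tr}\xi_i\xi_j=0\quad(i\ne j).$$
Orthogonality is automatic when the $\xi_j$ occupy disjoint sets of entries. Throughout, $C$ and $c$ denote large and small absolute constants.

**Theorem 1.** *Let $X$ be $\delta$-admissible and $L\ge\log n$.*

*(a) Fix vectors $u,w$ and a point $z$ with $\eta\ge C\delta L^2$. With probability at least $1-e^{-L}$,*
$$|u^*(G(z)-M(z))w|\le\frac{C\delta L^2}{\eta}\sqrt{(u^*\Im M(z)u)(w^*\Im M(z)w)}.$$

*(b) With probability at least $1-e^{-L}$, the Hausdorff distance satisfies*
$$d_H(\operatorname{sp}X,\Sigma)\le C\delta L^6 .$$

Neither $\sigma$ nor $\|A\|$ appears in these bounds.

**Corollary 2.** *(i) Let $X=A+n^{-1/2}(a_{pq})$, where the $a_{pq}$ are centered and $\mathbb E|a_{pq}|^k\le m_k$ for all $k$. Suppose the entries fall into mutually independent symmetric classes of size at most $\alpha$. Let $\varepsilon,D>0$ and $n\ge n_0(\varepsilon,D,(m_k))$. Then Theorem 1 holds with probability $1-n^{-D}$, with $C\delta L^2$ and $C\delta L^6$ both replaced by $n^\varepsilon\sqrt{\alpha/n}$.*

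*(ii) For every Hermitian matrix with jointly Gaussian entries, Theorem 1 holds with $\delta=v\sqrt L$.*

Part (i) needs neither of the conditions (C1), (C2) of [SS], and is informative for classes as large as $n^{1-\varepsilon}$. In the Gaussian semicircular case we reach a much finer scale.

**Theorem 3.** *Let $X$ be centered Gaussian, with any covariance such that $\mathbb EX^2=1$. Let $m=m(z)$ be the Stieltjes transform of the semicircle law and $\rho=\Im m$. If $L\ge\log n$, $\eta\rho\ge Cv^2L^2$ and $|u|=1$, then with probability at least $1-e^{-L}$,*
$$\Big|\frac1n\operatorname{Tr}G-m\Big|\le\frac{Cv^2L^2}{\eta},\qquad |u^*Gu-m|\le CvL\sqrt{\rho/\eta}.$$

When $v^2\asymp1/n$, these match the optimal bounds for Wigner matrices up to logarithms. Finally, we answer the question of [SS] in its distributional form.

**Corollary 4.** *In Corollary 2(i), let $A=0$ and let $\alpha$ be bounded. Suppose $\operatorname{Tr}f(X)-\mathbb E\operatorname{Tr}f(X)$ converges in law to $N(0,V(f))$ for every real polynomial $f$, as in [SS, Theorem 1]. Then $V$ extends by continuity, and the convergence holds for every real $f\in C^2(\mathbb R)$ of polynomial growth.*

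### Previous results

These are the best results I know at this level of generality. They are quoted from memory, without a literature search.

- For Gaussian $X$, Bandeira, Boedihardjo and van Handel [BBvH] proved $\|\mathbb EG-M\|\le v^2\sigma^2/\eta^5$. They also showed that $\operatorname{sp}X$ lies within $C\sqrt{v\sigma}(\log n)^{3/4}$ of $\Sigma$. Bandeira, Cipolloni, Schröder and van Handel [BCSvH] proved the reverse inclusion.
- Brailovskaya and van Handel [BvH] treated independent summands of operator norm at most $R$. The additional spectral error is of order $R^{1/3}\sigma^{2/3}$, up to logarithms.
- Local laws on the scale $1/n$ are known under extra structure: nondegenerate covariance together with decaying correlations [AEK, EKS], or particular symmetries [Alt].

For arbitrary classes of size $n^{o(1)}$, ignoring factors $n^{o(1)}$, the comparison is:

| Quantity | Previous | Here |
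|---|---|---|
| $d_H(\operatorname{sp}X,\Sigma)$, general entries | $n^{-1/6}$ | $n^{-1/2}$ |
| $d_H(\operatorname{sp}X,\Sigma)$, Gaussian entries | $n^{-1/4}$ | $n^{-1/2}$ |
| Smallest $\eta$ | $n^{-1/5}$ | $n^{-1/2}$ |
| Smallest bulk $\eta$ in the setting of Theorem 3 | $n^{-1/5}$ | $n^{-1}$ |

The earlier bounds have smaller powers of $\log n$, and [BvH] does not require orthogonal summands.

**Optimality of Theorem 1.** Let one class be a decoupled $k\times k$ diagonal block whose entries all equal $n^{-1/2}$ times the same random sign, and put $\delta=k/\sqrt n=\sqrt{\alpha/n}$. Let the rest of the matrix be any $\delta$-admissible matrix, shifted far from $0$. The block has eigenvalues $0$ and $\pm\delta$, but contributes $[-2\delta,2\delta]$ to $\Sigma$. Hence $d_H\ge\delta$. For the constant unit vector $u$ on the block and $\eta\ge\delta$, the two possible values of $u^*G(i\eta)u$ differ by at least $\delta/\eta^2\ge(\delta/\eta)\,u^*\Im Mu$. So both parts are sharp up to logarithms.

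**Method and credit.** We interpolate between $X$ and its free model and estimate a crossing term, as in [BBvH]. We also use subordination, the method of characteristics (Pastur; see [vSW]), a three-lines argument as in [BvH], and matrix amplification as in the work of Haagerup and Thorbjørnsen. There are two main new steps. In Section 4, errors are measured in weights for which the Ward identity sums the whole stability series. In Section 6, a spectral gap is detected from $M$ and $M'$ at a single point.

## 2. Preliminaries

In Sections 2–7, $X$ is $\delta$-admissible and $\ell=\log n$. Bessel's inequality gives
$$\sum_j|\operatorname{Tr}B\xi_j|^2\le\delta^2\|B\|_2^2,\qquad v\le\delta,\qquad\|\mathcal S[B]\|\le n\delta^2\|B\|.\tag2$$
Every subsum of the $\xi_j$ has norm at most $n\delta$. Diagonalizing the covariance gives $\mathcal S[B]=\sum_kA_kBA_k$, with pairwise orthogonal Hermitian $A_k$ and $\|A_k\|_2\le v$.

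Let $\epsilon_j$ be independent Bernoulli$(t)$ variables, and put
$$X_t=A+\sum_j\epsilon_j\xi_j,\qquad r=1-t,\qquad\omega=\min(1/r,n).$$
Then $\int_0^1\omega\,dt\le2\ell$. Primed random variables are independent copies, and $\mathbb E'$ averages over them.

If $B$ is Hermitian, $Y=\Im\Omega\ge1$ and $G=(B-\Omega)^{-1}$, we have the Ward identity and the bounds
$$\Im G=GYG^*=G^*YG,\qquad\|Y^{1/2}GY^{1/2}\|\le1,\qquad\|G\|\le1.\tag3$$

For $P,Q\ge0$, let $\|B\|_{P,Q}$ be the least $\gamma$ such that
$$|u^*Bw|\le\gamma\,(u^*Pu)^{1/2}(w^*Qw)^{1/2}\quad\text{for all }u,w.$$
Write $\|B\|_P=\|B\|_{P,P}$. By Cauchy–Schwarz,
$$\Big\|\sum_k U_kB_kV_k\Big\|_{\sum U_kP_kU_k^*,\ \sum V_k^*Q_kV_k}\le\sup_k\|B_k\|_{P_k,Q_k},\tag4$$
and likewise with expectations in place of sums.

**Lemma 5.** *Let $\mathcal Q[B]=\sum_kA_kBA_k$ for any Hermitian matrices $A_k$, and let $d_j$ be random matrices. Suppose that $\sum_k|\operatorname{Tr}BA_k|^2$ and $\sum_j\mathbb E|\operatorname{Tr}Bd_j|^2$ are at most $\beta^2\|B\|_2^2$ for all $B$. Then for deterministic $U,V$,*
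$$\sum_j\mathbb E\,\mathcal Q[Ud_jV]\,\mathcal Q[Ud_jV]^*\le\beta^4\|V\|^2\mathcal Q[UU^*],\tag5$$
$$\mathcal Q[UV]\,\mathcal Q[UV]^*\le\beta^2\|V\|_2^2\,\mathcal Q[UU^*].\tag6$$

*Proof.* We have $u^*\mathcal Q[Ud_jV]e_b=\operatorname{Tr}(d_jVB_b)$, where $B_b=\sum_kA_ke_bu^*A_kU$. So the quadratic form of the left side of (5) at $u$ is at most $\beta^2\|V\|^2\sum_b\|B_b\|_2^2$. By duality, $\|\sum c_kA_k\|_2\le\beta|c|$. Hence
$$\sum_b\|B_b\|_2^2=\sum_a\Big\|\sum_k(u^*A_kUe_a)A_k\Big\|_2^2\le\beta^2u^*\mathcal Q[UU^*]u.$$
For (6), use $|u^*\mathcal Q[UV]w|^2\le u^*\mathcal Q[UU^*]u\sum_k|VA_kw|^2$. The last sum is at most $\beta^2\|V\|_2^2|w|^2$. ∎

The next lemma replaces Itô's formula. Here $D$ denotes differentiation in $B$.

**Lemma 6.** *Let $\phi(B)$ be a smooth scalar function and $\Gamma(B,\zeta)$ a smooth vector-valued function of Hermitian matrices. Suppose that whenever $\|\zeta\|,\|\zeta'\|\le\delta$, the number $N=|\Gamma(B,\zeta)|+|\Gamma(B,\zeta')|$ satisfies*
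$$|D^3\phi(B)[\zeta,\zeta',\zeta']|\le\gamma N^2,\qquad|D\Gamma(B,\zeta')[\zeta]|\le N/10.\tag7$$
*Then*
$$\Big|\frac d{dt}\mathbb E\phi(X_t)-\frac12\sum_j\mathbb ED^2\phi(X_t)[\xi_j',\xi_j']\Big|\le C\gamma\sum_j\mathbb E|\Gamma(X_t,\xi'_j)|^2.$$

*Proof.* Along the segment $B+s\zeta$, $0\le s\le1$, Gronwall's inequality gives $N(s)\le2N(0)$. Consequently
$$|\Gamma(B+s\zeta,\zeta')-\Gamma(B,\zeta')|\le N(0)/5.\tag8$$
Put $B_j=X_t-\epsilon_j\xi_j$. The derivative in $t$ equals $\sum_j\mathbb E[\phi(B_j+\xi_j')-\phi(B_j)]$. Expand each term to second order. The linear term has mean zero. In the quadratic term, replace $B_j$ by $X_t$.

The pairs $(B_j,\xi_j)$ and $(B_j,\xi_j')$ have the same law. So by (7), the Taylor remainder and the replacement error are both at most $C\gamma a_j^2$, where $a_j=\|\Gamma(B_j,\xi'_j)\|_{L^2}$. Finally, (8) gives $a_j\le\|\Gamma(X_t,\xi_j')\|_{L^2}+\frac25a_j$. ∎

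For example, with $G$ as in (3) and $\delta\le1/10$, take
$$\phi=u^*Gw,\qquad\Gamma_{u,w}(B,\zeta)=(G^*\zeta G^*u,\ G\zeta Gw).$$
Then $|D\Gamma_{u,w}|\le\delta N$ and $|u^*G\zeta_1G\zeta_2G\zeta_3Gw|\le\delta|G^*\zeta_1G^*u|\,|G\zeta_3Gw|$. Thus for $G=(X_t-\Omega)^{-1}$ with $\Omega$ fixed,
$$\big|u^*\big(\partial_t\mathbb EG-\mathbb E\,G\mathcal S[G]G\big)w\big|\le C\delta\,\mathbb E\big(u^*G\mathcal S[GG^*]G^*u+w^*G^*\mathcal S[G^*G]Gw\big).\tag9$$

## 3. Concentration of the self-energy

We use the matrix Efron–Stein inequality [PMT, Theorem 4.2], in the form obtained by Hermitian dilation. Let $F$ be a bounded $n\times n$ matrix function of independent variables, and let $F_j$ be obtained by resampling the $j$th variable. For even $q\ge\ell$,
$$\big\|\,\|F-\mathbb EF\|\,\big\|_{L^q}\le C\sqrt q\,\|\mathsf V^{1/2}\|_{L^q}.\tag{10}$$
Here $\mathsf V$ is the larger of the norms of $\sum_j\mathbb E'(F_j-F)(F_j-F)^*$ and $\sum_j\mathbb E'(F_j-F)^*(F_j-F)$.

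**Lemma 7.** *Let $\delta^2\ell\le c$, $Y=\Im\Omega\ge1$ and $G=(X_t-\Omega)^{-1}$. Suppose deterministic matrices $1\le P,Q\le Y$ satisfy*
$$r\mathcal S[\mathbb E\,GPG^*]\le2P,\qquad r\mathcal S[\mathbb E\,G^*QG]\le2Q.$$
*Put $q=c_1\delta^{-2}$, with $c_1$ a small absolute constant. Then the random variables*
$$\|\mathcal S[GPG^*]\|_P,\qquad\|\mathcal S[G^*QG]\|_Q,\qquad\delta^{-1}\|\mathcal S[G-\mathbb EG]\|_{P,Q}$$
*have $L^q$ norm at most $C\omega$. In particular, they are at most $C\omega$ outside an event of probability $3e^{-q}$.*

*Proof.* Put $T=GPG^*$ and $\tilde T=G^*QG$. By (3),
$$GG^*\le T\le1,\qquad G^*G\le\tilde T\le1,\qquad TQT\le T.$$
If $r\le1/n$, the lemma follows from (2). So assume $\omega=1/r$, and define
$$\mathcal Q[B]=\mathcal S[B]+\sum_j\xi_jB\xi_j,\qquad\Lambda=1+r\|\mathcal Q[T]\|_P+r\|\mathcal Q[\tilde T]\|_Q .$$

Resampling $(\epsilon_j,\xi_j)$ adds $d_j=\epsilon_j'\xi_j'-\epsilon_j\xi_j$ to $X_t$. Conditionally on the unprimed variables, Lemma 5 applies with $\beta=2\delta$. Also $\|d_j\|_2\le2\delta$, and $\sum_j\mathbb E'd_jBd_j\le2\mathcal Q[B]$ for $B\ge0$.

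From $G_j=G-Gd_jG_j$ we get $T_j\le2T+8\delta^2GG^*\le3T$. Likewise $\tilde T_j\le3\tilde T$. The resolvent identity gives
$$G_j-G=-Gd_jG+Gd_jG_jd_jG,$$
$$T_j-T=-Gd_jT-Td_jG^*+Gd_jG_jd_jT+Td_jG_j^*d_jG^*+Gd_jT_jd_jG^*.$$
For each term $B_j$ on the right, we bound $\sum_j\mathbb E'\mathcal Q[B_j]\mathcal Q[B_j]^*$.

The first-order terms are $Ud_jV$ with $UU^*\le T$ and $\|V\|\le1$. By (5), they contribute at most $C\delta^4\mathcal Q[T]\le C\delta^4\Lambda P/r$.

The other terms are $Ud_jW_jd_jV$ with $\|V\|\le1$. By (6), applied to the factors $Ud_jW_j$ and $d_jV$, they contribute at most
$$C\delta^4\mathcal Q\Big[U\Big(\sum_j\mathbb E'd_jW_jW_j^*d_j\Big)U^*\Big].$$
If $U=G$, then $W_jW_j^*\le3T$, so the inner sum is at most $C\Lambda P/r$. If $U=T$, then $W_jW_j^*\le3\tilde T$, so the inner sum is at most $C\Lambda Q/r$. In both cases the argument of $\mathcal Q$ is at most $C\Lambda T/r$. Therefore
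$$\sum_j\mathbb E'\mathcal Q[B_j]\mathcal Q[B_j]^*\le C\delta^4\Lambda^2r^{-2}P\qquad\text{for }B_j=G_j-G\text{ or }T_j-T.\tag{11}$$
By symmetry, (11) holds with $Q$ in place of $P$ for $G_j^*-G^*$ and $\tilde T_j-\tilde T$. The same proof works with $\mathcal S$ in place of $\mathcal Q$ on the left.

Resampling changes $\mathcal Q[T]$ by $\mathcal Q[T_j-T]+\xi_j'T_j\xi_j'-\xi_jT_j\xi_j$. For $\xi\in\{\xi_j,\xi'_j\}$ we have $(\xi T_j\xi)^2\le3\delta^2\xi T\xi$. Since $P\ge1$, the matrix $F=rP^{-1/2}\mathcal Q[T]P^{-1/2}$ therefore has $\mathsf V\le C\delta^2\Lambda^2$. By exchangeability,
$$\mathbb E\,\xi_jT\xi_j=\mathbb E\,\xi_j'T_j\xi_j'\le3\mathbb E\,\xi_j'T\xi_j',$$
so $\|\mathbb EF\|\le8$. The same statements hold for $\tilde T$ and $Q$.

Round $q$ up to an even integer. Then (10) gives
$$\|\Lambda\|_{L^q}\le C+C\sqrt q\,\delta\|\Lambda\|_{L^q}.$$
As $\Lambda$ is bounded and $c_1$ is small, $\|\Lambda\|_{L^q}\le C$. This proves the first two bounds. For the third, apply (10) to $rP^{-1/2}\mathcal S[G]Q^{-1/2}$, which has $\mathsf V\le C\delta^4\Lambda^2$ by (11). ∎

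## 4. The expected resolvent

**Proposition 8.** *Let $\delta\ell\le c$, and let $Z$ be a matrix with $\Im Z\ge1$. Suppose $M=(A-Z-\mathcal S[M])^{-1}$ and $\Im M>0$. Then*
$$\|\mathbb E(X-Z)^{-1}-M\|_{\Im M}\le C\delta\ell .$$

*Proof.* **The interpolation.** Consider the pairs $(t,F)$ with $t\in[0,1]$, $\Im F\ge0$ and
$$F=\mathbb EG,\qquad G=(X_t-\Omega)^{-1},\qquad\Omega=Z+r\mathcal S[F].$$
They form a compact set, on which $\Im F>0$. Put $Y=\Im\Omega$ and
$$\mathcal C[B]=\mathbb E\,GBG,\qquad\mathcal C_1[B]=\mathbb E\,GBG^*,\qquad\mathcal C_2[B]=\mathbb E\,G^*BG,\qquad\mathcal T_i=r\mathcal S\mathcal C_i.$$
By (3),
$$\mathcal C_i[Y]=\Im F,\qquad Y\ge1+\mathcal T_i[Y].\tag{12}$$
By (4) and (12), the map $r\mathcal C\mathcal S$ has norm at most $1-1/\|Y\|$ for $\|\cdot\|_{\Im F}$. So the implicit function theorem applies at every solution. By compactness, the solution $F_0=M$ continues to a $C^1$ path on $[0,1]$. Its endpoint is necessarily $F_1=\mathbb E(X-Z)^{-1}$.

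Since $\dot\Omega=-\mathcal S[F]+r\mathcal S[\dot F]$, differentiation gives
$$\dot F=\sum_{k\ge0}(r\mathcal C\mathcal S)^k[\mathcal E],\qquad\mathcal E=\partial_t\mathbb EG-\mathbb E\,G\mathcal S[F]G,\tag{13}$$
where $\partial_t$ is taken at fixed $\Omega$.

**The weights.** Iterating (12) gives $\sum_k\mathcal T_i^k[1]\le Y$. Define
$$P=\sum_{k\ge0}2^{-k}\mathcal T_1^k[1],\qquad Q=\sum_{k\ge0}2^{-k}\mathcal T_2^k[1].$$
Then $1\le P,Q\le Y$, $\mathcal T_1[P]\le2P$ and $\mathcal T_2[Q]\le2Q$, so Lemma 7 applies. Moreover,
$$\sum_{k\ge0}\mathcal C_1\mathcal T_1^k[P]\le2\Im F,\qquad\sum_{k\ge0}\mathcal C_2\mathcal T_2^k[Q]\le2\Im F.\tag{14}$$

**The error.** The matrix $\mathcal E$ is the sum of $\mathbb E\,G\mathcal S[G-\mathbb EG]G$ and the error estimated in (9). We claim that
$$|u^*\mathcal Ew|\le C\delta\omega\big(u^*\mathcal C_1[P]u+w^*\mathcal C_2[Q]w\big).\tag{15}$$
The contribution of the good event of Lemma 7 satisfies this bound directly. Its complement $\mathcal B$ has probability at most $n^{-3}$. By (2), it contributes at most $Cn\delta^2\,\mathbb E\,1_{\mathcal B}(|G^*u|^2+|Gw|^2)$.

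By the resolvent identity, any two realizations of $|Gw|$ differ by a factor of at most $1+2n\delta\le n$. Hence
$$\mathbb E\,1_{\mathcal B}|Gw|^2\le n^{-1}\mathbb E|Gw|^2\le n^{-1}w^*\mathcal C_2[Q]w.$$
The same argument applies to $|G^*u|$, which proves (15).

Replacing $(u,w)$ by $(su,w/s)$ and optimizing gives $\|\mathcal E\|_{\mathcal C_1[P],\mathcal C_2[Q]}\le C\delta\omega$. By (4), the $k$th term of (13) obeys the same bound with weights $\mathcal C_1\mathcal T_1^k[P]$ and $\mathcal C_2\mathcal T_2^k[Q]$. Summing with (4) and (14), we obtain
$$\|\dot F\|_{\Im F}\le C\delta\omega.$$
Gronwall's inequality for $u^*\Im F_tu$ gives $\Im F_t\le2\Im M$. Integration in $t$ finishes the proof. ∎

In Sections 5 and 6 we rescale so that $\eta=1$. We write $M=M(z)$ and
$$\Omega_t=z+r\mathcal S[M],\qquad Y=\Im\Omega_t,\qquad G=(X_t-\Omega_t)^{-1},\qquad\Delta=\mathcal S[G-M].\tag{16}$$
Thus $G=M$ at $t=0$ and $G=G(z)$ at $t=1$. Note that $\mathcal S[\Im M]\le\omega Y$.

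**Corollary 9.** *If $\delta\ell\le c$, then for each $t$ the variable $\|\Delta\|_Y$ has $L^q$ norm at most $C\delta\ell\omega$. Hence, with probability at least $1-e^{-c/\delta^2}$,*
$$\|\Delta\|_Y\le C\delta\ell\omega,\qquad\mathcal S[\Im G]\le C\omega Y.\tag{17}$$

*Proof.* The matrix $X_t$ is $\delta$-admissible with covariance map $t\mathcal S$, and $M=(A-\Omega_t-t\mathcal S[M])^{-1}$. Proposition 8 gives $\|\mathbb EG-M\|_{\Im M}\le C\delta\ell\le1$. Therefore $\|\mathcal S[\mathbb EG-M]\|_Y\le C\delta\ell\omega$ and $r\mathcal S[\mathbb E\Im G]\le2Y$. Now apply Lemma 7 with $P=Q=Y$. ∎

## 5. Proof of Theorem 1(a)

By polarization, it suffices to treat $w=u$ with $u^*\Im Mu=1$. With $G$ from (16), put
$$g=u^*Gu-\Re(u^*Mu),\qquad y=\Im g\ge\max(|Gu|^2,|G^*u|^2).$$
At $t=0$ we have $g=i$. Fix a smooth real function $\chi$ with compact support in the upper half-plane. Let $\lambda=c/\delta\ge1$, and set
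$$\phi=e^{\lambda\chi(g)},\qquad\Gamma(B,\zeta)=\phi^{1/2}\big(y^{-1/2}\Gamma_{u,u}(B,\zeta),\ \lambda y^{-1}u^*G\zeta Gu\big).$$

We check (7). Put $b=\phi^{-1/2}N$. In directions chosen from $\zeta,\zeta'$,
$$|Dg|\le y\min(\delta,b/\lambda),\qquad|D^2g|\le2\delta by,\qquad|D^3g|\le6\delta b^2y.$$
For $k\le3$, the $k$th derivatives of $e^{\lambda\chi}$ at $g$ are bounded by $C(\lambda/y)^k\phi$. The chain rule gives $|D^3\phi|\le C\lambda\delta N^2$ and $|D\Gamma|\le C\lambda\delta N$. So (7) holds with $\gamma\le1$.

By (2), $\sum_j\mathbb E'|u^*G\xi_j'Gu|^2\le\delta^2y^2$. Since $GG^*\le\Im G$ and $G^*G\le\Im G$, it follows that
$$\sum_j\mathbb E'|\Gamma(X_t,\xi_j')|^2\le C\big(1+\|\mathcal S[\Im G]\|_Y\big)\phi .$$
The motion of $\Omega_t$ contributes $-u^*G\mathcal S[M]Gu$ to the derivative of $g$. Together with $\frac12\sum_j\mathbb E'D^2g[\xi'_j,\xi'_j]$, this makes $u^*G\Delta Gu$, whose modulus is at most $y\|\Delta\|_Y$. Lemma 6 now gives
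$$\frac d{dt}\mathbb E\phi\le C\,\mathbb E\big[(1+\lambda\|\Delta\|_Y+\|\mathcal S[\Im G]\|_Y)\phi\big]\le C\ell\omega\,\mathbb E\phi .$$
The last step uses (17). Its exceptional event contributes at most $Cne^{C\lambda-c/\delta^2}$, which is smaller than $\inf\phi\ge e^{-C\lambda}$.

Thus $\mathbb Ee^{\lambda(\chi(g)-\chi(i))}\le e^{C\ell^2}$ at $t=1$. By Markov's inequality, $\chi(g)-\chi(i)\le C\delta L^2$ outside an event of probability $e^{-L}/24$.

Choose $\chi_0$ with $\chi_0(i)=1$, and apply this to the six functions $\pm\chi_0$, $\pm\chi_0\Re(g-i)$ and $\pm\chi_0\Im(g-i)$. We obtain $\chi_0(g)\ge1/2$, and then $|g-i|\le C\delta L^2$. ∎

## 6. A criterion for a spectral gap

Define
$$\theta(z)=\|\eta M'(z)-\Im M(z)\|_{\Im M(z)} .$$
For real $\lambda$,
$$\Big|\frac\eta{(\lambda-z)^2}-\Im\frac1{\lambda-z}\Big|=\frac{2\eta}{|\lambda-z|}\,\Im\frac1{\lambda-z}.\tag{18}$$
Integrating against $\nu$ gives
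$$\theta(x+i\eta)\le2\eta/\operatorname{dist}(x,\Sigma).\tag{19}$$

**Proposition 10.** *There is an absolute $c_0>0$ with the following property. If $L\ge\log n$, $\delta L^3\le c_0\eta$ and $\theta(x+i\eta)\le c_0L^{-2}$, then*
$$\mathbb P\big(\operatorname{dist}(x,\operatorname{sp}X)\le\eta\big)\le e^{-L}.$$

*Proof.* Take $\eta=1$, use the notation (16), and write $\theta=\theta(z)$. Put $\tilde\zeta=Y^{-1/2}\zeta Y^{-1/2}$ and
$$H=Y^{-1/2}(X_t-\Re\Omega_t)Y^{-1/2},\qquad R=(H-i)^{-1}=Y^{1/2}GY^{1/2},\qquad\tilde{\mathcal S}[B]=\sum_j\mathbb E'\tilde\xi'_jB\tilde\xi'_j .$$
Let $h(s)=1+s^2$, $p=\lceil10L\rceil$, $f=h^{-p}$ and $\phi=\operatorname{Tr}f(H)$. At $t=1$ we have $H=X-x$. We show that $\mathbb E\phi$ stays small for all $t$.

**Step 1: consequences of small $\theta$.** Let $\Omega_t'$ be the derivative of $\Omega_t$ in $z$. Then $\Omega_t'-Y=r\mathcal S[M'-\Im M]$, so $\|\Omega_t'-Y\|_Y\le\theta$. Also,
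$$R^2-\Im R=2i(H+i)h(H)^{-2}.\tag{20}$$

At $t=0$ we have $M'=M\Omega_0'M$. By (3) and (4), $\|MYM-\Im M\|_{\Im M}\le2\theta$. Equivalently, $\|R^2-\Im R\|_{\Im R}\le2\theta$. Since $\Im R=h(H)^{-1}$, (20) gives $h(H)\ge\theta^{-2}\ge100$. Hence
$$\phi|_{t=0}\le n100^{-p}.\tag{21}$$

For general $t$, the matrix $\Delta$ is analytic in $z$. On the circle of radius $1/2$ around $z$, Harnack's inequality gives $\Im\Omega_t\le CY$. Apply Corollary 9, rescaled, at each point of this circle. By Cauchy's formula and Minkowski's inequality, $\|\Delta'\|_Y$ has $L^{q/4}$ norm at most $C\delta\ell\omega$. Now
$$\mathcal S[GYG-\Im G]=\Delta'+\mathcal S[G(Y-\Omega_t')G]+\mathcal S[M'-\Im M]-\Im\Delta .$$
Bound the right side in $\|\cdot\|_Y$ using (4) and (17), and take real and imaginary parts in (20). With probability at least $1-e^{-c/\delta^2}$, both (17) and the following bound hold:
$$\|\tilde{\mathcal S}[h(H)^{-2}]\|+\|\tilde{\mathcal S}[Hh(H)^{-2}]\|\le C(\theta+\delta\ell)\omega.\tag{22}$$

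**Step 2: the third-order error.** We check (7) for $\Gamma(B,\zeta)=R\tilde\zeta R^p$, measured in Hilbert–Schmidt norm. Let $J=|R|\le1$, so that $|\Gamma|=\|J\tilde\zeta J^p\|_2=\|J^p\tilde\zeta J\|_2$. Below, the $U_i$ are unitary functions of $H$, and each $\zeta_i$ is $\tilde\zeta$ or $\tilde\zeta'$.

The derivative $D\Gamma$ is a sum of $p+1$ terms
$$U_1J^{k_1}\zeta_1U_2J^{k_2}\zeta_2U_3J^{k_3},\qquad k_i\ge1,\quad k_1+k_2+k_3=p+2 .$$
Since $\phi=\operatorname{Tr}R^pR^{*p}$, the derivative $D^3\phi$ is a sum of at most $Cp^3$ terms
$$\operatorname{Tr}\big(\zeta_1U_1J^{k_1}\zeta_2U_2J^{k_2}\zeta_3U_3J^{k_3}\big),\qquad k_i\ge1,\quad k_1+k_2+k_3=2p+3 .$$
Take the supremum over the $U_i$ of the Hilbert–Schmidt norm in the first case, and of the modulus in the second. By the three-lines theorem, each supremum is log-convex in $(k_1,k_2,k_3)$. It is therefore largest at a vertex of the simplex, where two exponents equal $1$. There the first expression is at most $\delta N$, and the second is at most $\delta N^2$ by Cauchy–Schwarz.

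Thus (7) holds with $\gamma=Cp^3\delta$. On the event (17),
$$\sum_j\mathbb E'|\Gamma(X_t,\xi_j')|^2=\operatorname{Tr}f(H)\tilde{\mathcal S}[\Im R]\le C\omega\phi.\tag{23}$$

**Step 3: the main terms cancel.** Put $W=Y^{-1/2}\mathcal S[M]Y^{-1/2}$. By similarity, $\phi=\operatorname{Tr}f(Y^{-1}(X_t-\Re\Omega_t))$. So the motion of $\Omega_t$ contributes
$$\operatorname{Tr}\big[f'(H)\Re W+Hf'(H)\Im W\big].\tag{24}$$

Let $\mu_a,u_a$ be the eigenvalues and orthonormal eigenvectors of $H$, and put $s_{ab}=\sum_j\mathbb E'|u_a^*\tilde\xi_j'u_b|^2$. The second-order term of Lemma 6 is $\frac12\sum_{a,b}f'[\mu_a,\mu_b]s_{ab}$, where brackets denote a divided difference. We use the identity
$$\frac1{s-s'}=-\frac{s+s'}{h(s')}-\frac{h(s)(s+s')}{h(s')^2}+\frac{h(s)^2}{h(s')^2(s-s')}.$$
With $\psi=h^4f'$, and functions evaluated at $H$ inside traces, the second-order term becomes
$$\begin{aligned}
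&-\operatorname{Tr}\big[f'\,\tilde{\mathcal S}[\Re R]+Hf'\,\tilde{\mathcal S}[\Im R]\big]\\
&-\operatorname{Tr}\big[hf'\,\tilde{\mathcal S}[Hh^{-2}]+Hhf'\,\tilde{\mathcal S}[h^{-2}]\big]\\
&+\frac12\sum_{a,b}\frac{\psi[\mu_a,\mu_b]\,s_{ab}}{h(\mu_a)^2h(\mu_b)^2}.
\end{aligned}$$
Coinciding eigenvalues are covered by continuity.

Since $\|\tilde{\mathcal S}[R]-W\|=\|\Delta\|_Y$, the first line cancels (24) up to $Cp\delta\ell\omega\phi$. By (22), the second line is at most $Cp(\theta+\delta\ell)\omega\operatorname{Tr}h^{1-p}$.

For the third line, $\psi(s)$ is $-p$ times a sum of two products, each of $2p-7$ factors $(s\pm i)^{-1}$. The Leibniz rule for divided differences gives
$$|\psi[s,s']|\le4p^2\big(h(s)^{3-p}+h(s')^{3-p}\big).$$
So the third line is at most
$$4p^2\operatorname{Tr}h^{1-p}\tilde{\mathcal S}[h^{-2}]\le Cp^2(\theta+\delta\ell)\omega\operatorname{Tr}h^{1-p}.$$

**Step 4: conclusion.** We have $\phi\le\operatorname{Tr}h^{1-p}\le100(\phi+n100^{-p})$. By (2), the exceptional event contributes at most $Cp^3n^2e^{-c/\delta^2}\le100^{-p}$ to the derivative of $\mathbb E\phi$. Hence $\Phi=\mathbb E\phi+n100^{-p}$ satisfies
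$$\dot\Phi\le C\omega\big(p^2(\theta+\delta\ell)+p^3\delta\big)\Phi+100^{-p}\le\tfrac12\omega\Phi+100^{-p}$$
for small $c_0$. By (21), $\Phi(1)\le3n^2100^{-p}$.

An eigenvalue of $X$ in $[x-1,x+1]$ forces $\phi\ge2^{-p}$ at $t=1$. This has probability at most $3n^250^{-p}\le e^{-L}$. ∎

## 7. Proof of Theorem 1(b)

We need a converse to Proposition 10, and an analogue of it for $\Sigma$.

**Lemma 11.** *Let $L\ge\log n$, $\eta\ge C\delta L^2$ and $\kappa=\operatorname{dist}(x,\operatorname{sp}X)$. With probability at least $1-e^{-L}$,*
$$\theta(z)\le C\Big(\frac\eta\kappa+\frac{\delta L^2}\eta+e^{-L}\Big),\qquad\|\Im M(z)\|\le\frac{2\eta}{\kappa^2}.$$

*Proof.* A matrix norm is at most twice the numerical radius. So there is a deterministic $u$ with $u^*\Im M(z)u=1$ and $|u^*(\eta M'-\Im M)u|\ge\theta/2$. Let $g=u^*Gu$ and $m=u^*Mu$, as functions of the spectral parameter.

Apply Theorem 1(a), with $CL$ in place of $L$, at $z$ and at $\lceil e^L\rceil$ equally spaced points on the circle of radius $\eta/2$ around $z$. Then $\Im g(z)\le2$. By the Harnack and Schwarz–Pick inequalities, $\Im g$, $\Im m$, $\eta|g'|$ and $\eta|m'|$ are at most $C$ on the disc.

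It follows that $|g-m|\le C(\delta L^2/\eta+e^{-L})$ on the whole circle. Cauchy's formula gives the same bound for $\eta|g'(z)-m'(z)|$. By (18), $|\eta g'(z)-\Im g(z)|\le4\eta/\kappa$. This proves the first bound. For the second, apply Theorem 1(a) to a top eigenvector of $\Im M(z)$. ∎

**Lemma 12.** *If $L\ge C\log n$, $\delta L^3\le c_0\eta$ and $\theta(x_0+i\eta)\le c_0L^{-2}$, then $x_0\notin\Sigma$.*

*Proof.* Rescale so that $\eta=1$; then $\delta\le1$. Let $(E_b)$ be an orthonormal basis of the Hermitian $N\times N$ matrices, so that $\sum_b E_b^2=N$. With independent random signs, the matrix
$$A\otimes1+N^{-1/2}\sum_{a,b}\pm A_a\otimes E_b$$
is $(\delta/\sqrt N)$-admissible. By uniqueness in (1), its Dyson equation has solution $M\otimes1$, so it has the same function $\theta$.

Put $L_k=3^kL$ and $\eta_k=e^{-L_k/30}$, so that $\eta_{k+1}=\eta_k^3$. Let $X^{(k)}$ be the matrix above with $N=\lceil e^{L_k/2}\rceil$. It has dimension at most $e^{L_k}$ and is $e^{-L_k/4}$-admissible. Let $I=(x_0-\frac12,x_0+\frac12)$. We claim that for all $k\ge0$ and $x\in I$,
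$$\mathbb P\big(\operatorname{dist}(x,\operatorname{sp}X^{(k)})\ge\eta_k\big)\ge1/2.\tag{25}$$

For $k=0$, this follows from Proposition 10 at $x_0+i$. Suppose it holds for $k$. The event in (25) intersects the event of Lemma 11 for $X^{(k)}$ at $x+i\eta_{k+1}$. Since $L$ is large, we obtain the deterministic bounds
$$\theta(x+i\eta_{k+1})\le C\big(\eta_k^2+L_k^2e^{-3L_k/20}+e^{-L_k}\big)\le c_0L_{k+1}^{-2},\qquad\|\Im M(x+i\eta_{k+1})\|\le2\eta_k .$$
The first bound and Proposition 10 for $X^{(k+1)}$ give (25) for $k+1$.

The second bound shows that $\Im M(x+i\eta_k)\to0$ uniformly on $I$. By Stieltjes inversion, $\nu(I)=0$. ∎

*Proof of Theorem 1(b).* Replacing $L$ by a fixed multiple, we may assume $L\ge C\log n$, and a failure probability $Cn^2e^{-L}$ suffices. Put $\eta=C_1\delta L^4$ with $C_1$ large. Both $\operatorname{sp}X$ and $\Sigma$ lie in $\mathcal I=\operatorname{sp}A+[-2n\delta,2n\delta]$. Every subset of $\mathcal I$ has a $\delta$-net of at most $Cn^2$ points.

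Take such a net of $\{x\in\mathcal I:\operatorname{dist}(x,\Sigma)\ge2\eta L^2/c_0\}$. By (19), Proposition 10 and a union bound, this set contains no eigenvalue of $X$. So $\operatorname{sp}X$ lies within $C\delta L^6$ of $\Sigma$.

Conversely, for $x\in\Sigma$, Lemma 12 gives $\theta(x+i\eta)>c_0L^{-2}$. Our choices ensure that $C(\delta L^2/\eta+e^{-L})\le c_0L^{-2}/2$. Lemma 11 then gives $\operatorname{dist}(x,\operatorname{sp}X)\le C\eta L^2$ with probability at least $1-e^{-L}$. A union bound over a net of $\Sigma$ finishes the proof. ∎

## 8. Proof of Theorem 3

Write $X=\sum_k g_kA_k$, with independent standard Gaussians $g_k$ and orthogonal $A_k$ satisfying $\|A_k\|_2\le v$. In this section, let $X_t=\sum_k b_k(t)A_k$ with independent Brownian motions $b_k$. Put
$$G=(X_t-z-(1-t)m)^{-1},\qquad\eta_t=\eta+(1-t)\rho,\qquad\Delta=\mathcal S[G]-m.$$
At $t=0$ we have $G=m$ and $\Delta=0$. Itô's formula gives
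$$dG=-G\,dX_t\,G+G\Delta G\,dt.$$
Since $\rho\le1$ and $\eta\rho\ge v^2\ge1/n$,
$$\int_0^1\frac\rho{\eta_t}\,dt\le2L,\qquad\int_0^1\frac{dt}{\eta_t^2}\le\frac1{\eta\rho}.$$

Let $\beta=C_1v^2L^2$, and choose the constant in the hypothesis so that $\beta\le c\eta\rho$. Stop the process when $\eta_t\|\Delta\|$ reaches $\beta$. Until then, $\|\Delta\|\le\rho$ and
$$\|\mathcal S[GG^*]\|\le(\rho+\|\Delta\|)/\eta_t.$$

Consider the stopped martingale $N_t=-\int_0^t\eta_s\mathcal S[G\,dX_s\,G]$. By (5), its Hermitian dilation $\hat N$ has quadratic variation rate at most $2v^4\rho/\eta_t$. We have $D^2\operatorname{Tr}e^B[\zeta,\zeta]\le\operatorname{Tr}e^B\zeta^2$. By Itô's formula, $\operatorname{Tr}\exp(\lambda\hat N_t-\lambda^2v^4\int_0^t\rho/\eta_s\,ds)$ is therefore a supermartingale. Hence $\sup_t\|N_t\|\le Cv^2L$ with probability at least $1-e^{-L}/2$.

The process $U=\eta_t\Delta-N_t$ satisfies
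$$\dot U=\mathcal S[G(U+N_t)G]-\frac\rho{\eta_t}(U+N_t).$$
The upper right derivative of $\|U\|$ is thus at most $\beta\eta_t^{-2}\|U\|+3\rho\eta_t^{-1}\|N_t\|$. Gronwall's inequality gives $\eta_t\|\Delta\|\le Cv^2L^2$, with $C$ independent of $C_1$. For large $C_1$, the process is therefore never stopped. Since $\operatorname{Tr}\mathcal S[G]=\operatorname{Tr}G$, the first bound follows.

For the second bound, stop also when $\Im u^*Gu$ reaches $2\rho$. Until then, $|Gu|^2=|G^*u|^2\le2\rho/\eta_t$. So $u^*Gu$ has total drift at most $2\beta/\eta$ and quadratic variation at most $4v^2\rho/\eta$. Outside a further event of probability $e^{-L}/2$,
$$|u^*Gu-m|\le C\sqrt{\beta\rho/\eta}<\rho.$$
So this stopping time is not reached either. ∎

## 9. Proofs of the corollaries

*Proof of Corollary 2.* In both cases, $X-A$ is a sum of independent centered matrices $\xi_j$ lying in fixed orthogonal subspaces. There is one for each class in (i), and $\xi_j=g_jA_j$ in (ii). We truncate them without changing $A$ or $\mathcal S$.

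Take $\tau=n^{\varepsilon/2}\sqrt{\alpha/n}$ in (i) and $\tau=Cv\sqrt L$ in (ii). Let
$$\pi_j=\tau^{-2}\,\mathbb E\big[\|\xi_j\|_2^2\,1_{\|\xi_j\|_2>\tau}\big].$$
Then $\sum_j\pi_j$ is smaller than any power of $1/n$ in (i), and at most $e^{-3L}$ in (ii).

If $\pi_j>0$, let $\mathcal B_j$ be the union of $\{\|\xi_j\|_2>\tau\}$ and an independent event of probability $\pi_j$. Then $\pi_j\le\mathbb P(\mathcal B_j)\le2\pi_j$ and $\mathbb E[\|\xi_j\|_2^2\mid\mathcal B_j]\le2\tau^2$. On $\mathcal B_j$, replace $\xi_j$ by
$$\mathbb E[\xi_j\mid\mathcal B_j]+\sum_k\pm\sqrt{\lambda_k}\,e_k,$$
where $\lambda_k,e_k$ diagonalize the conditional covariance and the signs are independent.

This preserves the mean, the covariance and the subspace. The new summand has Hilbert–Schmidt norm at most $2\tau$. So, with probability at least $1-2\sum_j\pi_j$, the matrix $X$ equals a $2\tau$-admissible matrix with the same $M$. Apply Theorem 1 with parameter $(D+1)\log n$ in (i) and $2L$ in (ii). ∎

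*Proof of Corollary 4.* Here constants may depend on $\alpha$ and the $m_k$. We have $v^2\le C/n$ and $\sigma\le C$. By Corollary 2, the spectrum lies in a fixed interval with probability $1-O(n^{-D})$ for every $D$. Multiplying a test function of polynomial growth by a fixed smooth cutoff therefore changes its trace by $o(1)$ in $L^2$.

Let $f\in C^2$ have compact support, and put $B_j=X-\xi_j$. The scalar Efron–Stein inequality and Taylor's formula give
$$\operatorname{Var}\operatorname{Tr}f(X)\le C\sum_j\mathbb E\big(|\operatorname{Tr}f'(B_j)\xi_j'|^2+\|f''\|_\infty^2\|\xi_j\|_2^4\big).$$
Also $\|f'(B_j)-f'(X)\|_2\le\|f''\|_\infty\|\xi_j\|_2$ and $\sum_j\mathbb E\|\xi_j\|_2^4\le C$. Hence, uniformly in $n$,
$$\operatorname{Var}\operatorname{Tr}f(X)\le Cnv^2\|f'\|_\infty^2+C\|f''\|_\infty^2\le C\|f\|_{C^2}^2.$$
Approximate $f$ by polynomials in $C^2$ on the support of the cutoff. The centered traces then converge in $L^2$, uniformly in $n$. This gives both the continuous extension of $V$ and the Gaussian limit. ∎

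## References

- [AEK] O. Ajanki, L. Erdős, T. Krüger, *Stability of the matrix Dyson equation and random matrices with correlations*, Probab. Theory Related Fields (2019).
- [AlEK] J. Alt, L. Erdős, T. Krüger, *The Dyson equation with linear self-energy: spectral bands, edges and cusps*, Doc. Math. (2020).
- [Alt] J. Alt, *The local semicircle law for random matrices with a fourfold symmetry*, J. Math. Phys. (2015).
- [BBvH] A. Bandeira, M. Boedihardjo, R. van Handel, *Matrix concentration inequalities and free probability*, Invent. Math. (2023).
- [BCSvH] A. Bandeira, G. Cipolloni, D. Schröder, R. van Handel, *Matrix concentration inequalities and free probability II*, arXiv (2024).
- [BvH] T. Brailovskaya, R. van Handel, *Universality and sharp matrix concentration inequalities*, Geom. Funct. Anal. (2024).
- [HRS] J. W. Helton, R. Rashidi Far, R. Speicher, *Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints*, Int. Math. Res. Not. (2007).
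- [EKS] L. Erdős, T. Krüger, D. Schröder, *Random matrices with slow correlation decay*, Forum Math. Sigma (2019).
- [PMT] D. Paulin, L. Mackey, J. Tropp, *Efron–Stein inequalities for random matrices*, Ann. Probab. (2016).
- [SS] J. Schenker, H. Schulz-Baldes, *Gaussian fluctuations for random matrices with correlated entries*, arXiv (2006).
- [vSW] P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. (2019).
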